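\documentclass[12pt]{article}
\usepackage[DIV12]{typearea}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cH}{H}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\sEnd}{\mathcal{E}nd\,}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Sy}[1]{\mathfrak{S}_{#1}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
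\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Universal Extensions of Tautological Sheaves: Stability, Deformations and Symplectic Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The construction of irreducible symplectic manifolds from moduli spaces of stable bundles can be iterated, starting from any member of Beauville's two series. For every $a\geq2$, every manifold of $K3^{[n]}$ type carries a smooth compact moduli space of stable twisted vector bundles which is of $K3^{[a^2(n-1)+1]}$ type. An analogous result is proven for all manifolds of generalised Kummer type. As an application, rational Hodge isometries between projective manifolds of $K3^{[n]}$ and $K3^{[n']}$ type are algebraic, also when $n\neq n'$.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

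\section{Introduction}
All known deformation types of irreducible symplectic manifolds come from moduli spaces of sheaves on $K3$ or abelian surfaces. In \cite{Wan13} Wandel asked whether this process can be iterated, with the surface replaced by an irreducible symplectic manifold of higher dimension. He proved the stability of several tautological sheaves on Hilbert schemes and generalised Kummer varieties. He also pointed out two difficulties: their moduli spaces can be singular, and the sheaves need not deform with the manifold.

Stability of tautological bundles on all Hilbert schemes was established in \cite{Sta16}, and smooth components of moduli spaces on Kummer varieties were found in \cite{RZ21,KRZ24}. These results need the underlying surface. For a general deformation of the manifold much less is known. Markman's bundles \cite{Mar24} give moduli spaces on manifolds of $K3^{[n]}$ type which are Fourier--Mukai partners, and so have the same dimension as the manifold \cite{BBMVZ26}. Kernels of this kind for the Kummer series are constructed in \cite{DWZ26}. On \emph{fourfolds} of $K3^{[2]}$ type, Bottini \cite{Bot24} obtained manifolds of type OG10, and O'Grady obtained manifolds of $K3^{[a^2+1]}$ type (\cite{OG26a} and its sequel; see the introduction of \cite{BBMVZ26}). To our knowledge, a step which raises the dimension was available for no other deformation type. In particular, it could not be repeated.

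In this article we carry out such a step for both infinite series and in every dimension. Let $X'$ be an irreducible symplectic manifold, projective or not, with a K\"ahler class which is orthogonal to no nonzero element of $\NS X'$. We prove that the moduli space of slope stable twisted vector bundles on $X'$ has the following \emph{smooth compact connected components} (Theorem \ref{thmmain}).
\begin{itemize}
\item If $X'$ is of $K3^{[n]}$ type, $n\geq2$, then for every $a\geq2$ there is a component which is an irreducible symplectic manifold of $K3^{[a^2(n-1)+1]}$ type.
\item If $X'$ is a deformation of the Kummer variety $K_n(A)$ of dimension $2n-2\geq4$, then for every $a>n^3$ prime to $n(n-1)(n-2)$ there is a hyperk\"ahler component whose Albanese fibres are deformations of $K_{a^2n}(A)$.
\end{itemize}
The output is again an admissible input, so every manifold of either series starts an infinite tower. Conversely, every manifold of $K3^{[a^2(n-1)+1]}$ type is such a moduli space (Corollary \ref{corall}). The universal bundles extend Markman's theorem on Hodge isometries to manifolds of different dimensions (Corollary \ref{corhodge}). We do not obtain new deformation types. Remark \ref{remnonew} explains why hyperholomorphic bundles on manifolds of $K3^{[n]}$ type cannot yield any in dimension at least $20$.

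Our bundles are universal extensions of generalised tautological bundles. They are the values of a variant of the $\mathbb{P}$-functors of Addington \cite{Add16} and Meachan \cite{Mea15}, in which the structure sheaf is replaced by a spherical or semi-homogeneous bundle. On the Hilbert square the general extension has no quotient term, and we recover the bundles of \cite{OG26a}. In all other cases this term is needed in our proof that the discriminant stays of Hodge type. The deformation argument follows Verbitsky \cite{Ver96a} and Markman \cite{Mar20,Mar24}. Most of the work goes into compactness: we start from a moduli space on the surface which contains sheaves that are not locally free and not slope stable, and we show that all its members become slope stable vector bundles.

The text is arranged as follows. Chapter 1 introduces the generalised tautological sheaves and recalls Verbitsky's results. In Chapter 2 we define the universal extensions, compute their extension groups and prove that they are locally free. Their Chern classes and their stability are the subject of Chapter 3. In Chapter 4 we deform the moduli space together with the manifold and draw the conclusions.

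\subsection*{Notations and conventions}
\begin{itemize}
\item We work over $\CC$. Functors applied to complexes are derived, and $F^\vee$ is the derived dual. Homomorphisms between equivariant objects are equivariant.
\item We write $v(F)$ for the Mukai vector and $\langle\,,\rangle=-\chi$ for the Mukai pairing. The Beauville--Bogomolov form is $q$, and $q^{-1}$ denotes the dual tensor in $\cH^2\otimes\cH^2$ as well as its image in $\cH^4$.
\item For a class $V$ of nonzero rank we set $\kappa(V):=\ch_2(V)-c_1(V)^2/(2\rk V)$. This is a multiple of the discriminant and is defined for projective bundles, too.
\item We identify a twisted vector bundle, up to tensoring with line bundles, with its projective bundle $\mc P$. The bundle of trace-free endomorphisms is $\ad\mc P$.
\end{itemize}

\section{Preliminaries}
Throughout we treat two cases in parallel.
\begin{itemize}
\item[(K)] $S$ is a projective $K3$ surface, $n\geq2$, $\varepsilon:=1$, $Y:=S^n$ and $X:=S^{[n]}$.
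\item[(A)] $S$ is an abelian surface, $n\geq3$, $\varepsilon:=0$, $Y\subset S^n$ is the kernel of the summation map and $X:=K_n(S)$.
\end{itemize}
Thus $\dim X=2d$ with $d:=n-1+\varepsilon\geq2$. The projections are denoted by $p_i\colon Y\to S$.

\subsection{Geometric Considerations}
Every class in $\cH^2(X,\QQ)$ has the form $\lambda_X+k\delta$, where $\lambda\in\cH^2(S,\QQ)$ and $2\delta$ is the exceptional divisor. Its square is $\lambda^2-2(n-\varepsilon)k^2$.

Let $X\xleftarrow{\rho}I\xrightarrow{\tau}Y$ be the isospectral Hilbert scheme, restricted to $X$ in case (A). The map $\rho$ is finite and flat, and its fibres $I_\xi$ are subschemes of $Y$ whose functions form the regular representation of $\Sy n$. The functor
\[\Psi:=(\rho_*\tau^*(-))^{\Sy n}\colon D^b_{\Sy n}(Y)\to D^b(X)\]
is an equivalence (\cite{BKR01,Hai01}; see \cite{Kru18} for this form and \cite{Mea15} for case (A)). It maps an equivariant vector bundle $V$ to a vector bundle of the same rank. Let $t(V)$ be the trace of a transposition on the fibre of $V$ at a fixed point. Along the ramification divisor of $\rho$ the cokernel of $\rho^*\Psi V\to\tau^*V$ is generically the $(-1)$-eigenspace of the transposition. Hence, if $c_1(V)=\sum p_i^*\lambda$, then
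\begin{equation}\label{eqc1}
c_1(\Psi V)=\lambda_X-\tfrac12(\rk V-t(V))\,\delta.
\end{equation}

For $g\in\Sy n$ let $\age g$ be $n$ minus the number of cycles of $g$. Put $\ch_g(V):=\sum_\zeta\zeta\ch(V_\zeta)$, where the $V_\zeta$ are the eigenbundles of $g$ on $V|_{Y^g}$.

\begin{lem}\label{lemlrr}
There are linear maps $\Theta_g\colon\cH^{\mathrm{ev}}(Y^g,\CC)\to\cH^{\mathrm{ev}}(X,\CC)$ such that $\ch(\Psi V)=\sum_g\Theta_g(\ch_gV)$ for all $V$. The map $\Theta_g$ raises degrees by at least $2\age g$, and it turns multiplication by $\sum p_i^*\lambda$ into multiplication by $\lambda_X$.
\end{lem}

\begin{proof}
The Lefschetz--Riemann--Roch theorem for singular varieties \cite{BFQ79}, applied to $\rho$, provides homology classes $\ell_g$ on $I^g$ with
\[\ch(\Psi V)\,\mathrm{td}_X=\frac1{n!}\sum_g\rho_*\big(\tau^*\ch_g(V)\cap\ell_g\big).\]
Since the Hilbert--Chow morphism is semismall, we have $\dim I^g\leq2d-\age g$. The last claim is the projection formula.
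\end{proof}

\subsection{Generalised Tautological Sheaves}\label{sectaut}
Let $\Sy{n-1}\subset\Sy n$ be the stabiliser of $1$. A \emph{datum of rank $r$} consists of a bundle $E$ of rank $r$ on $S$, an $\Sy{n-1}$-equivariant bundle $G$ on $Y$ and an $\Sy n$-equivariant bundle $\EE$ on $Y$ with $\EE\simeq G\otimes p_1^*E$. Permuting the factors, we get $\EE\simeq G_i\otimes p_i^*E$ with $G_1=G$. We only consider the \emph{trivial datum}, in which all three bundles are trivial of rank one, and the following ones.

In case (K) let $E$ be a spherical bundle, that is, $\cH^*(\sEnd E)=\cH^*(\mc O_S)$. Put $G:=\bigotimes_{i\geq2}p_i^*E$ and $\EE:=E^{\boxtimes n}$.

In case (A) let $\pi\colon S'\to S$ be an isogeny whose kernel $\Gamma$ has order $r$ prime to $n(n-1)(n-2)$, and let $L$ be a symmetric line bundle defining a principal polarisation on $S'$. We get an isogeny $\pi_Y\colon Y'\to Y$. Put
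\[E:=\pi_*L^n,\qquad \EE:=\pi_{Y*}\bigotimes\nolimits_ip_i^*L^{n-1}.\]
By the theorem of the cube we have, on $Y'$,
\[\bigotimes\nolimits_ip_i^*L^{n-1}\simeq p_1^*L^n\otimes\bigotimes\nolimits_{2\leq i<k}(p_i-p_k)^*L.\]
The last factor comes from $Y'/\Gamma_1$, where $\Gamma_1:=\{((1-n)\gamma,\gamma,\dots,\gamma)\mid\gamma\in\Gamma\}$. Let $G$ be its pushforward from $Y'/\Gamma_1$ to $Y$. All line bundles are linearised so that the action on the fibre at the origin is trivial. As $p_1$ maps $\Gamma_1$ isomorphically to $\Gamma$, we have $Y'=(Y'/\Gamma_1)\times_SS'$, and base change gives $\EE\simeq G\otimes p_1^*E$.

These three bundles are projectively flat. The Euler characteristics of the line bundles defining $E$ and $\EE$ are prime to $r$, so $E$ and $\EE$ are simple semi-homogeneous bundles. By \cite{Muk78} such a bundle $V$ satisfies $\sEnd V\simeq\bigoplus_{\alpha\in\Sigma(V)}\alpha$, where $\Sigma(V):=\{\alpha\in\Pic^0\mid V\otimes\alpha\simeq V\}$ has order $(\rk V)^2$.

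In both cases $\rk\EE=r^d$.

\begin{defi}
For $V\in D^b(S)$ the \emph{generalised tautological object} is
\[T(V):=\mathrm{Ind}_{\Sy{n-1}}^{\Sy n}(G\otimes p_1^*V)=\bigoplus\nolimits_iG_i\otimes p_i^*V.\]
The \emph{universal extension} $\Phi(V)$ is the cone of the natural map $\RHom(E,V)\otimes\EE\to T(V)$.
\end{defi}

For the trivial datum $\Psi T(V)$ is the usual tautological object \cite{Kru18}. We write $B_k:=\bigoplus_{i=0}^k\CC[-2i]$ and denote by $\bar\sigma$ a generator of $\cH^2(\mc O_Y)^{\Sy n}$.

\begin{lem}\label{lemcoh}
Multiplication by the powers of $\bar\sigma$ induces isomorphisms
\begin{gather*}
\RHom(\EE,\EE)\cong B_d,\qquad (Rp_{1*}\sEnd G)^{\Sy{n-1}}\simeq\mc O_S\otimes B_{d-1},\\
(Rp_{12*}\sHom(G_1,G_2))^{\Sy{n-2}}\simeq(E\boxtimes E^\vee)\otimes B_{d-2}.
\end{gather*}
\end{lem}

\begin{proof}
For $k=0,1,2$ let $p\colon Y\to S^k$ be the projection to the first $k$ factors. We claim that the product map $p^*(\sEnd E)^{\boxtimes k}\to\sEnd\EE$ becomes an isomorphism under $Rp_*$. In case (K) this is the K\"unneth formula. In case (A) the image of $\Sigma(E)^n$ in $\Pic^0Y=\widehat S^n/\widehat S$ lies in $\Sigma(\EE)$ and has order $r^{2d}$, so it equals $\Sigma(\EE)$. Its elements which are trivial on the fibres of $p$ are exactly those of $p^*\Sigma(E)^k$, and the others have no direct images. This proves the claim.

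Cancelling the factors pulled back from $S^k$, we see that the natural maps $\mc O_Y\to\sEnd\EE$, $\mc O_Y\to\sEnd G$ and $p_1^*E\otimes p_2^*E^\vee\to\sHom(G_1,G_2)$ become isomorphisms under $Rp_*$ for $k=0,1,2$, respectively. Finally, the $\Sy{n-k}$-invariant cohomology of the structure sheaf of a fibre of $p$ has the basis $1,\bar\sigma,\dots,\bar\sigma^{d-k}$.
\end{proof}

\begin{lem}\label{lemchar}
Put $\mu:=c_1(\EE)/r^d$. In degrees at most $4-2\age g$ we have
\[r^{-d}e^{-\mu}\ch_g(\EE)=\begin{cases}1+\varepsilon(r^{-2}-1)\sum_ip_i^*\pt&\text{if }g=1,\\ r^{-\age g}&\text{otherwise.}\end{cases}\]
\end{lem}

\begin{proof}
In case (K) the equation $v(E)^2=-2$ means $\ch E=re^{c_1(E)/r}(1+(r^{-2}-1)\pt)$. A cycle of length $l$ contributes to $\ch_g(\EE)$ the Chern character of the $l$-th Adams operation of $E$. In case (A) only the $g$-fixed sheets of $\pi_Y$ contribute to the trace. As $r$ is prime to $n$, there are $r^{d-\age g}$ of them over each point of $Y^g$.
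\end{proof}

\subsection{Slopes and Hyperholomorphic Bundles}
By the Fujiki relation, the degree of a sheaf on an irreducible symplectic manifold with respect to a K\"ahler class $\omega$ is a positive multiple of $q(c_1,\omega)$. For an ample class $H$ on $S$ we use the polarisations $H_N:=NH_X-\delta$, $N\gg0$, of \cite{Wan13}.

We call a class in $\cH^4$ \emph{invariant} if it stays of type $(2,2)$ under all deformations of the manifold. It suffices to test this on small deformations. Invariant classes form a vector space which contains $c_2$ and $q^{-1}$. They are fixed by the group $SU(2)$ of every hyperk\"ahler metric.

A projective bundle $\mc P$ is \emph{stable} if the associated twisted bundle is slope stable. Equivalently, it has a Hermite--Einstein connection without nonzero parallel sections of $\ad\mc P$ \cite{Per21}. On an irreducible symplectic manifold such a bundle has no automorphisms, and the Zariski tangent space of the moduli space is $\cH^1(\ad\mc P)$. We use the results of \cite{Ver96a} in their form for projective bundles (cf.\ \cite[Sect.\ 6]{Mar20}).

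\begin{thm}[Verbitsky]\label{thmver}
Let $\mc P$ be a stable projective bundle on a compact hyperk\"ahler manifold, not necessarily irreducible, such that $\kappa(\mc P)$ is fixed by $SU(2)$.
\begin{itemize}
\item[a)] Its Hermite--Einstein connection is hyperholomorphic, that is, the curvature is fixed by $SU(2)$. Every hyperholomorphic unitary connection is integrable and Hermite--Einstein for all complex structures of the twistor family.
\item[b)] The numbers $h^i(\ad\mc P)$ are the same for all these complex structures.
\item[c)] Where the moduli space is smooth, the induced complex structures and the $L^2$-metric form a hyperk\"ahler structure on it.
\end{itemize}
\end{thm}

We call a K\"ahler class \emph{generic} if it is orthogonal to no nonzero element of the N\'eron--Severi group. The very general member of its twistor family then has trivial Picard group. On such a manifold the K\"ahler cone is the positive cone \cite{Huy99}. Moreover, stability does not depend on the K\"ahler class, because it just means that there is no nonzero twisted subsheaf of smaller rank. Any two marked manifolds with trivial Picard group in the same connected component of the moduli space are joined by a \emph{generic twistor path}, that is, a chain of twistor lines meeting at manifolds with trivial Picard group \cite{Ver96b}.

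\section{The Universal Extensions}
In this chapter we fix a datum and a moduli space $M$ of sheaves on $S$. We show that the universal extensions turn $M$ into a complete family of simple vector bundles on $X$.

\subsection{The Moduli Space on the Surface}
We choose integers $a,r,j$ with $jr=an$, and a surface with $\NS S=\ZZ H$, as follows.
\begin{itemize}
\item[(K)] Let $a\geq2$, $r:=an$ and $j:=1$. Let $H^2=4r-2$, and let $E$ be the stable spherical bundle with Mukai vector $(r,H,2)$.
\item[(A)] Let $a>n^3$ be prime to $n(n-1)(n-2)$, $r:=a$ and $j:=n$. Let $\NS S'=\ZZ L$, and let $\Gamma\subset S'$ be cyclic of order $r$. Then $\pi^*H=rL$ and $v(E)=(r,nH,n^2)$.
\end{itemize}
In both cases the pair $(\rk E,c_1(E))$ is primitive, so $E$ is $\mu$-stable. Put $v:=v(E^\vee)$. Every sheaf with the slope of $E^\vee$ has its Mukai vector in $\ZZ v+\ZZ\pt$. Let
\[w:=av-j\,\pt,\qquad\text{so that}\quad w^2=2a^2(n-\varepsilon),\]
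and let $M$ be the moduli space of Gieseker semistable sheaves with Mukai vector $w$. Explicitly, $w$ equals $(ar,-aH,2a-1)$ or $(a^2,-anH,n(an-1))$. Rank, degree and Euler characteristic are coprime. Hence all these sheaves are stable and there is a universal family $\mc F$ \cite[Sect.\ 4.6]{HL10}.

By \cite{Yos01}, $M$ is a connected projective manifold of dimension $w^2+2$. In case (K) it is of $K3^{[a^2(n-1)+1]}$ type. In case (A) its Albanese fibres are deformations of $K_{a^2n}(S)$, and $S\times\widehat S$ permutes them transitively. From now on $Z$ denotes an Albanese fibre of $M$, so $Z=M$ in case (K). Again by \cite{Yos01}, Mukai's homomorphism $w^\perp\to\cH^2(Z,\ZZ)$ is an isometry.

\begin{lem}\label{lemgood}
Every Albanese fibre $Z$ contains a $\mu$-stable locally free sheaf.
\end{lem}

\begin{proof}
It suffices to find one in $M$. We construct $\mu$-stable bundles with Mukai vector $w_k:=kv-j\,\pt$ for $1\leq k\leq a$. A subsheaf of colength $j$ in $E^\vee$ is $\mu$-stable with vector $w_1$. In its moduli space the sheaves of colength $l>0$ in their double dual have dimension at most $(w_1^2+2-2lr)+l(r+1)<w_1^2+2$. This settles $k=1$.

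Let $F'$ be a $\mu$-stable bundle with vector $w_{k-1}$. We have $c:=\langle w_{k-1},v\rangle=an-2\varepsilon(k-1)\geq2$. A nonsplit extension $F_0$ of $E^\vee$ by $F'$ is a simple bundle, and $F'$ is its only nontrivial saturated subsheaf of the same slope. Suppose that no small deformation of $F_0$ is $\mu$-stable. Saturated destabilising subsheaves of the general deformation specialise to subsheaves of finite colength $l$ in $F'$. The quotients are $\mu$-stable with vector $v+l\,\pt$, whose square $v^2-2lr$ must be at least $-2$. Thus $l=0$, and the general deformation of $F_0$ is an extension of deformations of $E^\vee$ and $F'$. These extensions depend on at most
\[(w_{k-1}^2+2)+(v^2+2)+c-1=w_k^2+2-(c-1)\]
parameters. This is a contradiction, since $F_0$ has $w_k^2+2$ moduli.
\end{proof}

\begin{defi}
For $F\in M$ we put $Q_F:=\Psi\Phi(F^\vee)\in D^b(X)$.
\end{defi}

\subsection{Extension Groups}
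Gieseker stability gives $\Hom(E^\vee,F)=0$ for $F\in M$. Thus, for $V=F^\vee$, the complex $\RHom(E,V)$ lives in degrees $0,1$ and $\RHom(V,E)$ lives in degrees $1,2$.

\begin{prop}\label{propext}
For $F,F'\in M$ and $i\leq1$ we have $\Ext^i(Q_F,Q_{F'})\cong\Ext^i(F',F)$. Furthermore, $\Hom(\EE,\Phi(F^\vee))=0$, and $T(F^\vee)$ is simple.
\end{prop}

\begin{proof}
Put $V:=F^\vee$ and $V':=F'^\vee$. By Lemma \ref{lemcoh}, applying $\RHom(\EE,-)$ to the map defining $\Phi(V')$ gives
\[\RHom(E,V')\otimes B_d\to\RHom(E,V')\otimes B_{d-1}.\]
This map is the identity on the first summand and commutes with multiplication by $\bar\sigma$. Therefore $\RHom(\EE,\Phi V')\cong\RHom(E,V')[1-2d]$, which lives in degrees $\geq3$. Consequently $\RHom(\RHom(E,V)\otimes\EE,\Phi V')$ lives in degrees $\geq2$, and
\[\Ext^i(\Phi V,\Phi V')\cong\Ext^i(TV,\Phi V')\cong\Ext^i(V,T^R\Phi V')\qquad\text{for }i\leq1.\]
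Here $T^R=(Rp_{1*}\sHom(G,-))^{\Sy{n-1}}$ is the right adjoint of $T$. Lemma \ref{lemcoh} gives $T^R\EE\simeq E\otimes B_{d-1}$ and
\begin{equation}\label{eqtrt}
T^RTV'\simeq\big(V'\otimes B_{d-1}\big)\oplus\big(\RHom(E,V')\otimes E\otimes B_{d-2}\big).
\end{equation}
As before, the map from $\RHom(E,V')\otimes T^R\EE$ to the second summand is the identity on $\RHom(E,V')\otimes E\otimes B_{d-2}$. We are left with an exact triangle
\[\RHom(E,V')\otimes E[2-2d]\to V'\otimes B_{d-1}\to T^R\Phi V'.\]
Under $\RHom(V,-)$ the first term lands in degrees $\geq2d-1\geq3$. This proves the first claim. Simplicity of $TV$ follows from (\ref{eqtrt}) and $\Hom(V,E)=0$.
\end{proof}

\subsection{Local Freeness}
Put $\mc U:=\Psi\EE$ and $\mc T:=((p_1\tau,\rho)_*\tau^*G)^{\Sy{n-1}}$. The sheaf $\mc T$ on $S\times X$ is flat over $X$. Its fibres have length $nr^{d-1}$, and $\Psi T(V)=R\pr_{X*}(V\otimes\mc T)$. For $\xi\in X$ and $W:=\cH^0(\EE|_{I_\xi})$ we have
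\[\mc U_\xi=W^{\Sy n}\subset W^{\Sy{n-1}}=\cH^0(E\otimes\mc T_\xi).\]
These inclusions define a map $E^\vee\boxtimes\mc U\to\mc T$, whose cone we denote by $\mc K[1]$. The definition of $\Phi$ now reads
\begin{equation}\label{eqkernel}
Q_F\simeq R\pr_{X*}R\sHom(F,\mc K)[1].
\end{equation}
Note that $v(\mc K_\xi)=r^dv-nr^{d-1}\pt=(r^d/a)\,w$. For the trivial datum, $\mc K$ would be the universal ideal sheaf.

The following estimates control the short subsheaves and quotients of $\mc T_\xi$. They hold for all $\xi$, reduced or not.

\begin{lem}\label{lemest}
Let $1\leq l\leq j$.
\begin{itemize}
\item[a)] If $T'\subset\mc T_\xi$ has length $l$, then $\dim\big(\mc U_\xi\cap\cH^0(E\otimes T')\big)\leq l^2$.
\item[b)] If $T''$ is a quotient of $\mc T_\xi$ of length $l$, then $\mc U_\xi\to\cH^0(E\otimes T'')$ has rank greater than $lr/n$.
\end{itemize}
\end{lem}

\begin{proof}
Let $D:=\cH^0(E\otimes T')\subset W^{\Sy{n-1}}$ in a), and $D:=\cH^0(E\otimes T'')^\vee\subset(W^\vee)^{\Sy{n-1}}$ in b). Put $D_i:=(1\,i)D$, so $D_1=D$. The space $D_i$ has dimension $rl$ and is preserved by the local endomorphisms of $E$ acting through $p_i$. The intersection in a) lies in $D_1\cap D_2$. The rank in b) equals $rl-\dim D_0$, where
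\[D_0:=\Big\{f\in D\;\Big|\;\sum\nolimits_i(1\,i)f=0\Big\}.\]

\emph{Case (K).} Here $l=1$. Trivialise $E$ near $\xi$, so that $W=(\CC^r)^{\otimes n}\otimes\mc O_{I_\xi}$. In both parts $D=\CC^r\otimes z$ for a nonzero tensor $z$ in the remaining factors. If $x\otimes z$ is fixed by $(1\,2)$ and $x\neq0$, then $z$ is divisible by $x$ in the second slot. This determines $x$ up to a scalar, which proves a).

Suppose that $D_0$ contains $x_1\otimes z,\dots,x_n\otimes z$ with independent $x_i$. Complete the $x_i$ to a basis. Given indices $i_2,\dots,i_n$, choose $k\leq n$ different from all of them. In $\sum_i(1\,i)(x_k\otimes z)=0$ only the first term contributes to the coefficient of $x_k\otimes x_{i_2}\otimes\dots\otimes x_{i_n}$. So all coefficients of $z$ vanish, which is absurd. Thus the rank in b) is at least $an-(n-1)>a=r/n$.

\emph{Case (A).} Here the $n$ actions of $\sEnd E$ do not commute, and we replace the tensor decomposition by a trace estimate. Choose a finite subscheme of $S$ whose $n$-th power contains $I_\xi$, and trivialise the line bundles $\alpha\in\Sigma(E)$ on it. The isomorphisms $E\otimes\alpha\simeq E$ become automorphisms $u_\alpha$ of the restriction of $E$. Multiplying by units, we can make the $u_\alpha$ belonging to a basis of $\Sigma(E)$ have the same orders as the basis elements. Let $\Lambda_i$ be the group generated by their pullbacks under $p_i$. Since $\EE$ is simple, all elements of $\Lambda_1,\dots,\Lambda_n$ commute up to constants. They therefore generate a finite group, and we choose an invariant Hermitian form on $W$, respectively $W^\vee$.

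We claim that the commutator pairing on $p_1^*\Sigma(E)\times p_2^*\Sigma(E)$ is nondegenerate. The group $\Sigma(E)$ is an extension of $\Gamma$ by the character group $\widehat\Gamma$. A fibre of $\EE$ is a sum of lines indexed by a fibre of $\pi_Y$. On it $p_i^*\widehat\Gamma$ acts diagonally, through characters of the $i$-th coordinate. The quotient $\Gamma$ of $p_i^*\Sigma(E)$ permutes the lines through the translations in $(1\,i)\Gamma_1$. Thus $\widehat\Gamma^2$ is isotropic, and its pairing with the quotient $\Gamma^2$ is given by the matrix $\left(\begin{smallmatrix}1-n&1\\1&1-n\end{smallmatrix}\right)$. The determinant $n(n-2)$ is prime to $r$, which proves the claim. It follows that, for $i\neq k$, every nonzero subspace preserved by $\Lambda_i$ and $\Lambda_k$ has dimension at least $r^2$.

Let $P_i$ be the orthogonal projection onto $D_i$. It commutes with $\Lambda_i$. For $k\neq i$ let $\bar P_i$ be the average of its conjugates under $\Lambda_k$. This is a positive semidefinite operator of trace $rl$ which commutes with $\Lambda_i$ and $\Lambda_k$. Its eigenvalues are therefore at most $rl/r^2$, and
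\[\tr(P_iP_k)=\tr(\bar P_iP_k)\leq\frac lr\cdot rl=l^2.\]
Since $\dim(D_1\cap D_2)\leq\tr(P_1P_2)$, part a) follows. By the Cauchy--Schwarz inequality,
\[\dim\sum D_i=\rk\sum P_i\geq\frac{(\tr\sum P_i)^2}{\tr\big((\sum P_i)^2\big)}\geq\frac{(nrl)^2}{nrl+n(n-1)l^2}\geq nrl-n(n-1)l^2.\]
The space $D_0$ embeds into the kernel of $\bigoplus D_i\to\sum D_i$. Hence the rank in b) is at least $rl-n(n-1)l^2$. This exceeds $lr/n$, because $r>n^3\geq n^2l$.
\end{proof}

\begin{prop}\label{propfree}
The $Q_F$, $F\in M$, are the fibres of a vector bundle $\mc Q$ of rank $2a(n-\varepsilon)r^d$ on $M\times X$.
\end{prop}

\begin{proof}
Lemma \ref{lemest} b) with $l=1$ shows that $E^\vee\otimes\mc U_\xi\to\mc T_\xi$ is surjective. So $\mc K$ is a flat family of subsheaves $\mc K_\xi\subset E^\vee\otimes\mc U_\xi$ of finite colength. By (\ref{eqkernel}), base change and Serre duality it suffices to prove
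\[\Hom(F,\mc K_\xi)=0=\Hom(\mc K_\xi,F).\]
Then $\mc Q$ is the relative $\mc Ext^1(\mc F,\mc K)$, of rank $(r^d/a)w^2$. The sheaves $F$ and $\mc K_\xi$ are $\mu$-semistable with the slope of $E^\vee$. The image $J$ of a nonzero map in either direction has this slope, too. Write $v(J)=kv-l\,\pt$ with $1\leq k\leq a$.

Let $J$ be the image of a map $F\to\mc K_\xi$. Its saturation in $E^\vee\otimes\mc U_\xi$ is $E^\vee\otimes U'$ for a subspace $U'$ of dimension $k$, and $J$ has colength $l$ in it. The image of $E^\vee\otimes U'$ in $\mc T_\xi$ is nonzero and has length at most $l$. Gieseker stability of $F$ gives $l\leq kj/a\leq j$. By Lemma \ref{lemest} a) we get $k\leq l^2\leq kj^2/a$. This is impossible, since $j^2<a$.

Let $J$ be the image of a map $\mc K_\xi\to F$. Passing to double duals, we find that $J^{**}=E^\vee\otimes U''$ for a quotient $U''$ of $\mc U_\xi$ of dimension $k$. The sheaf $J^{**}/J$ is a quotient of $\mc T_\xi$ of length $l$, and Gieseker stability gives $l\geq kj/a$. Choose a quotient $T''$ of $J^{**}/J$ of length $l':=\min(l,j)\geq kj/a$. The map $\mc U_\xi\to\cH^0(E\otimes T'')$ factors through $U''$, so its rank is at most $k\leq l'a/j=l'r/n$. This contradicts Lemma \ref{lemest} b).
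\end{proof}

\section{Chern Classes and Stability}
We first prove that $\kappa(Q_F)$ is invariant and that the general $Q_F$ is stable. Stability of the remaining members will follow from a hyperholomorphic connection on the whole family.

\subsection{Chern Classes}
Let $\mc G$ be a family of sheaves on $S$ with Mukai vector $cw$, $c>0$, over a simply connected projective manifold $B$. Multiplying by the exponential of a suitable class in $\cH^2(B,\QQ)$, we bring $v(\mc G)$ into the form
\[cw+g_1+g_2+\dots,\qquad g_i\in\cH^{\mathrm{ev}}(S)\otimes\cH^{2i}(B),\quad\langle w,g_1\rangle=0.\]
The omitted terms have degree at least three on $B$. If $\mc G'$ is a second such family over $B'$, then by Grothendieck--Riemann--Roch the relative complex $R\sHom(\mc G,\mc G')[1]$ on $B\times B'$ has
\begin{equation}\label{eqgrr}
\kappa=c'\langle w,g_2\rangle-\langle g_1,g_1'\rangle+c\langle w,g_2'\rangle.
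\end{equation}
The next lemma is due to Markman \cite{Mar20,Mar23}.

\begin{lem}\label{lemmarkman}
For the universal family over $Z$ the class $\langle w,g_2\rangle$ is invariant. The same holds for the universal ideal sheaf over $X$, with $w$ replaced by $(1,0,\varepsilon-n)$.
\end{lem}

\begin{proof}
Take $\mc G'=\mc G$ in (\ref{eqgrr}) and restrict to the diagonal. Up to trivial summands the complex becomes the class of the tangent bundle. Since Mukai's homomorphism is an isometry, $\langle g_1,g_1\rangle=q^{-1}$. Thus $2\langle w,g_2\rangle=q^{-1}-c_2$.
\end{proof}

\begin{prop}\label{propinv}
The class $\kappa(Q_F)$ is invariant.
\end{prop}

\begin{proof}
We keep $S$ fixed and let the datum vary. For a datum of rank $r$ let $V$ be a rational class with $\ch V=a(\ch E-\frac nr\pt)$ and $a\neq0$. For our fixed datum $F^\vee$ is such a class. We have $\chi(E,V)=-a(n-2\varepsilon)$. If $f(g)$ is the number of fixed letters of $g$, then
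\[\ch_g(\Phi V)=a\,\ch_g(\EE)\Big(f(g)+n-2\varepsilon-nr^{-2}\sum_{g(i)=i}p_i^*\pt\Big).\]
Let $\mc V$ be one of $\Psi\EE$ and $\Psi\Phi V$. Put $b:=1$ in the first case and $b:=1-\frac1{n-\varepsilon}$ in the second. By Lemmata \ref{lemlrr} and \ref{lemchar}, up to the exponential of a class in $\cH^2$, we have
\[\frac{\ch\mc V}{\rk\mc V}=(1+x+x')+\frac br(u+u')+\frac{z}{r^2}\qquad\text{in degrees at most four.}\]
Here $x,u\in\cH^2$ and $x',u'\in\cH^4$ depend on $S$ and $n$ only: the first bracket is $\Theta_1(1-\varepsilon\sum p_i^*\pt)$, and the second is the sum of the $\Theta_g(1)$ over all transpositions. The class $z\in\cH^4$ depends on which of the two cases we are in, but neither on the datum nor on $a$. Hence
\begin{equation}\label{eqkappa}
\frac{\kappa(\mc V)}{\rk\mc V}=A_0+\frac brA_1+\frac1{r^2}\Big(z-\frac{b^2u^2}2\Big),\qquad A_0:=x'-\frac{x^2}2,\quad A_1:=u'-xu.
\end{equation}

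By Lemma \ref{lemcoh} the trace-free part of $\Ext^2(\Psi\EE,\Psi\EE)$ vanishes. So the projective bundle of $\Psi\EE$ extends to all small deformations of $X$, and $\kappa(\Psi\EE)$ is invariant. There are data of infinitely many ranks on $S$. In case (K) take the kernels of the evaluation maps of $\mc O(kH)$, $k\gg0$. In case (A) compose $\pi$ with multiplication by integers prime to $n(n-1)(n-2)$. Therefore $A_0$ and $A_1$ are invariant.

Now let $\mc V=\Psi\Phi V$. For the trivial datum and $a=1$, the class $\kappa(\mc V)$ is invariant by (\ref{eqkernel}), (\ref{eqgrr}) and Lemma \ref{lemmarkman}. Hence the last bracket in (\ref{eqkappa}) is invariant, and so is $\kappa(\mc V)$ for every datum.
\end{proof}

\begin{prop}\label{propproduct}
There is a Hodge isometry $\varphi\colon\cH^2(Z,\QQ)\to\cH^2(X,\QQ)$ such that
\[\kappa(\mc Q|_{Z\times X})=\kappa_Z-r^{d-1}(\mathrm{id}\otimes\varphi)(q^{-1})+\kappa_X,\]
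where $\kappa_Z$ and $\kappa_X$ are pullbacks of invariant classes from the factors. There are arbitrarily large $N$, the same for all $Z$, for which $\varphi^{-1}(H_N)$ is ample.
\end{prop}

\begin{proof}
Apply (\ref{eqgrr}) to $\mc F$ and $\mc K$. The outer terms are invariant by Lemma \ref{lemmarkman} and Proposition \ref{propinv}. For a rational topological $K$-class $y$ on $S$ with $\chi(y\otimes F)=0$, and for $\mc G\in\{\mc F,\mc K\}$, let $\theta_{\mc G}(y)$ be the first Chern class of the direct image of $y\otimes\mc G$. The map $\theta_{\mc F}$ is an isometry for the form $-\chi(y,y)$, and the middle term of (\ref{eqgrr}) is $-(\mathrm{id}\otimes\theta_{\mc K}\theta_{\mc F}^{-1})(q^{-1})$.

To compute $\theta_{\mc K}$, write $\ch y=\ch(E)(k+\lambda+l\,\pt)$ with $\lambda\in\cH^2(S,\QQ)$. The condition on $y$ says that $\chi(y\otimes E^\vee)=2\varepsilon k+r^2l$ equals $nk$. The sheaf $E\otimes\mc T$ has generic rank $r^d$ on the universal subscheme. Its direct image is $\Psi T(E)$, and $T(E)$ is $\EE$ tensored with the permutation representation. Using (\ref{eqc1}) and $t(\EE)=r^{d-1}$, we obtain
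\[\theta_{\mc K}(y)=nk\,c_1(\Psi\EE)-k\,c_1(\Psi T(E))-r^d\lambda_X=r^{d-1}(k\delta-r\lambda_X).\]
On the other hand,
\[-\chi(y,y)=r^2\lambda^2-2\varepsilon k^2-2r^2kl=r^2\lambda^2-2(n-\varepsilon)k^2=q(k\delta-r\lambda_X).\]
Thus $\varphi:=r^{1-d}\theta_{\mc K}\theta_{\mc F}^{-1}$ is an isometry. It respects the Hodge structures because $\kappa(\mc Q)$ is algebraic.

Let $y$ be $-[\mc O_S]-m[\mc O_H]$ plus the appropriate multiple of the class of a point. For $m\gg0$ the class $\theta_{\mc F}(y)$ is ample on all fibres of the determinant morphism \cite[8.1.11 and 8.1.12]{HL10}, hence on every $Z$. For this $y$ we have $k=-1$ and $r\lambda=c_1(E)-mH$. So $\varphi(\theta_{\mc F}(y))=(mH-c_1(E))_X-\delta$.
\end{proof}

\subsection{Stability}
As in \cite{Wan13,Sta16}, we compare subsheaves on $X$ with invariant subsheaves on $Y$.

\begin{lem}\label{lemstab}
There is an $N_0$ such that $Q_F$ is $\mu_{H_N}$-stable for all $N\geq N_0$ and all $\mu$-stable locally free $F\in M$.
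\end{lem}

\begin{proof}
For such an $F$ we have $\Hom(F,E^\vee)=0$. With $e:=a(n-2\varepsilon)$ we get an exact sequence of equivariant bundles
\[0\to T(F^\vee)\to\Phi(F^\vee)\to\EE^{\oplus e}\to0.\]
The outer terms have the same slope with respect to $\sum p_i^*H$. They are polystable, being sums of tensor products of Hermite--Einstein bundles. (In case (A) we use flat metrics, for which the $p_i$ are Riemannian submersions up to scale.) Both $T(F^\vee)$ and $\EE$ are simple as equivariant bundles. So neither has a nontrivial invariant saturated subsheaf of the same slope.

Let $Q'\subset Q_F$ be a nontrivial saturated subsheaf and put $\alpha:=c_1(Q')/\rk Q'-c_1(Q_F)/\rk Q_F$. The restriction of $Q'$ to the complement of the exceptional divisor determines an invariant saturated subsheaf $V'\subset\Phi(F^\vee)$. The diagonals have codimension two in $Y$, so the semistability of $\Phi(F^\vee)$ gives $q(\alpha,H_X)\leq0$.

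Suppose first that $q(\alpha,H_X)<0$. Then $q(\alpha,H_X)\leq-(\rk Q_F)^{-2}$. Fix an ample $H_{N_1}$. As the family $\mc Q$ is bounded, $q(\alpha,H_{N_1})$ has an upper bound independent of $F$ and $Q'$. Hence $q(\alpha,H_N)<0$ for all $N$ beyond a uniform $N_0$.

Now suppose that $q(\alpha,H_X)=0$. Then $V'\cap T(F^\vee)$ is zero or $T(F^\vee)$. If it is zero, the reflexive sheaf $V'$ is isomorphic to a sum of copies of $\EE$, contrary to Proposition \ref{propext}. Therefore $V'$ is the preimage of a summand $\EE^{\oplus k}$ with $k<e$, and $Q'=\Psi V'$. The ratio $t/\rk$ equals $\frac{n-2}{nr}$ for $T(F^\vee)$ and $\frac1r$ for $\EE$. By (\ref{eqc1}), $\alpha$ is a negative multiple of $\delta$. Since $q(\delta,H_N)>0$, we are done.
\end{proof}

\begin{thm}\label{thmspecial}
For suitable $N\gg0$ the bundle $Q_F$ is $\mu_{H_N}$-stable for every $F\in M$. The map $F\mapsto Q_F$ is an isomorphism of $M$ onto a connected component of the moduli space of $\mu_{H_N}$-stable bundles on $X$.
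\end{thm}

\begin{proof}
Choose $N\geq N_0$ as in Proposition \ref{propproduct}. Fix an Albanese fibre $Z$ and put $\eta:=\varphi^{-1}(H_N)$. We claim that $\mc Q|_{Z\times X}$ is stable with respect to $s\eta+H_N$ for $s\gg0$. Consider a nonzero subsheaf of smaller rank, and let $\beta+\alpha\in\cH^2(Z)\oplus\cH^2(X)$ be its $c_1/\rk$ minus that of $\mc Q$. The degree of this class is a positive multiple of
\[q(\alpha,H_N)+Cs^{-1}q(\beta,\eta)\]
with a constant $C>0$. By Lemmata \ref{lemgood} and \ref{lemstab} the general $Q_F$ is stable, so the first term is at most $-(\rk\mc Q)^{-2}$. Restricting to a general slice $Z\times\{\xi\}$, we see that $q(\beta,\eta)$ is bounded above. This proves the claim.

Endow $Z$ and $X$ with the Ricci-flat metrics in the classes $s\eta$ and $H_N$. Choose the symplectic forms so that $\varphi$ maps one to a positive multiple of the other. The group $SU(2)$ acts on $\cH^2$ by rotating the three K\"ahler classes and fixing their orthogonal complement. So $\varphi$ is $SU(2)$-equivariant. By Proposition \ref{propproduct}, $\kappa(\mc Q|_{Z\times X})$ is fixed by the group $SU(2)$ of the product, and by Theorem \ref{thmver} the projective bundle of $\mc Q|_{Z\times X}$ has a hyperholomorphic connection. Its restriction to \emph{every} slice $\{F\}\times X$ is hyperholomorphic, hence Hermite--Einstein. Thus every $Q_F$ is polystable. It is simple by Proposition \ref{propext}, and therefore stable.

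By the same proposition the classifying morphism of $\mc Q$ is injective, and the Zariski tangent spaces of the target along its image have dimension $\dim M$. Locally the target embeds into a manifold of dimension $\dim M$, and an injective holomorphic map between manifolds of equal dimension is an open embedding. Hence the classifying morphism is an open embedding. Its image is closed because $M$ is compact.
\end{proof}

\section{Deformations and Moduli Spaces}
We now move the component of Theorem \ref{thmspecial} to an arbitrary deformation of $X$.

\subsection{Deformations of the Manifold $X$}

\begin{lem}\label{lemtwistor}
Let $X'$ be an irreducible symplectic manifold with a K\"ahler class $\omega$ and twistor family $(X'_t,\omega_t)$. Let $M'$ be a smooth compact connected component of the moduli space of $\omega$-stable projective bundles with invariant $\kappa$. Then $M'$ is hyperk\"ahler, and the member $M'_t$ of its twistor family is a smooth compact connected component of the moduli space of $\omega_t$-stable projective bundles on $X'_t$. The topological type of the universal bundle does not depend on $t$.
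\end{lem}

\begin{proof}
Fix the topological type of the bundles. By Theorem \ref{thmver} a), the moduli space on $X'_t$ is homeomorphic to the space of gauge classes of irreducible hyperholomorphic connections. This space and its universal projective bundle do not depend on $t$. So $M'$ underlies a connected component $M'_t$ for every $t$. By b) the dimension of $M'_t$ equals that of each of its Zariski tangent spaces, so $M'_t$ is smooth. Now apply c).
\end{proof}

\begin{thm}\label{thmmain}
Let $X'$ be an irreducible symplectic manifold with a generic K\"ahler class $\omega'$.
\begin{itemize}
\item[a)] Let $X'$ be of $K3^{[n]}$ type, $n\geq2$, and let $a\geq2$. Then the moduli space of $\omega'$-stable twisted vector bundles of rank $2a(n-1)(an)^n$ on $X'$ has a connected component which is an irreducible symplectic manifold of $K3^{[a^2(n-1)+1]}$ type.
\item[b)] Let $X'$ be a deformation of $K_n(A)$, $n\geq3$, and let $a>n^3$ be prime to $n(n-1)(n-2)$. Then the moduli space of $\omega'$-stable twisted vector bundles of rank $2na^n$ on $X'$ has a connected component which is a compact hyperk\"ahler manifold of dimension $2a^2n+2$. Its Albanese fibres are irreducible symplectic manifolds deformation equivalent to $K_{a^2n}(A)$.
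\end{itemize}
\end{thm}

\begin{proof}
Let $N$ be as in Theorem \ref{thmspecial}, and let $\omega_1$ be a generic K\"ahler class on $X$. For the classes $\alpha$ attached to nontrivial saturated subsheaves of the $Q_F$ we have $q(\alpha,H_N)\leq-(\rk\mc Q)^{-2}$, while $q(\alpha,\omega_1)$ is bounded above. So all $Q_F$ are stable with respect to $\omega:=H_N+s\omega_1$ for small $s>0$, and we can choose $s$ such that $\omega$ is generic. Thus $M$ is a smooth compact component of the moduli space of $\omega$-stable projective bundles on $X$. The class $\kappa$ is invariant by Proposition \ref{propinv}.

The twistor lines of $(X,\omega)$ and $(X',\omega')$ contain manifolds with trivial Picard group. Join two of these by a generic twistor path, and apply Lemma \ref{lemtwistor} to one line after the other. At the points where we change lines, stability does not depend on the K\"ahler class. We arrive at a smooth compact hyperk\"ahler component $M'$ on $X'$ which is deformation equivalent to $M$. The Albanese map of a compact K\"ahler manifold with trivial canonical bundle is a fibre bundle, so the Albanese fibres deform along with $M$.
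\end{proof}

The bundles are untwisted along the whole locus on which their determinant stays algebraic. This is the property which is asked about for tautological sheaves at the end of \cite{Wan13}.

\begin{cor}
Let $\mc L\in\Pic X$ be such that $h:=c_1(Q_F\otimes\mc L)$ is ample, and let $(X',h')$ be a very general polarised deformation of $(X,h)$. Then the moduli space of $\mu_{h'}$-stable untwisted vector bundles on $X'$ has a smooth compact connected component deformation equivalent to $M$.
\end{cor}

\begin{proof}
The Picard rank of $X'$ is one, so $h'$ is generic. Choose the twistor path so that it transports $h$ to $h'$. The Brauer class of the resulting bundles is induced by $h'/\rk\mc Q$, and hence trivial.
\end{proof}

\subsection{Consequences for Manifolds of $K3^{[n]}$ Type}
In case (K) the universal projective bundle on $M'\times X'$ has the topological type of $\mc Q$. By Proposition \ref{propproduct} the mixed K\"unneth component of its class $\kappa$ defines a Hodge isometry
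\[\varphi\colon\cH^2(M',\QQ)\to\cH^2(X',\QQ).\]

\begin{cor}\label{corall}
Let $n,a\geq2$. Every manifold of $K3^{[a^2(n-1)+1]}$ type is isomorphic to a connected component of a moduli space of stable twisted vector bundles on some manifold of $K3^{[n]}$ type.
\end{cor}

\begin{proof}
Let $\Pic X'=0$, or equivalently $\Pic M'=0$. For every K\"ahler class $\eta$ on $M'$ one of $\pm\varphi(\eta)$ is a K\"ahler class on $X'$. Along its twistor line $\varphi$ remains a Hodge isometry. So the family $M'_t$ of Lemma \ref{lemtwistor} is the twistor family of $\eta$. Thus every generic twistor path starting at $M'$ is induced by one starting at $X'$. A given manifold of the deformation type of $M'$ lies on a twistor line through the end of such a path.
\end{proof}

The case $n=n'$ of the next result is the main theorem of \cite{Mar24}, which we use in the proof. The case $n=2$ belongs to the setting of O'Grady's work.

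\begin{cor}\label{corhodge}
Let $X_1$ and $X_2$ be projective manifolds of $K3^{[n]}$ and $K3^{[n']}$ type, with $n,n'\geq2$. Every Hodge isometry $f\colon\cH^2(X_1,\QQ)\to\cH^2(X_2,\QQ)$ is induced by an algebraic cycle.
\end{cor}

\begin{proof}
Comparing discriminants, we see that $(n-1)(n'-1)$ is a square. Choose $a,a'\geq2$ with $a^2(n-1)=a'^2(n'-1)$. Theorem \ref{thmmain} yields moduli spaces $M_i$ on $X_i$ of the same deformation type, with Hodge isometries $\varphi_i$. The $M_i$ carry integral $(1,1)$-classes of positive square, so they are projective \cite{Huy99}.

Subtracting from the class $\kappa$ of the universal bundle its restrictions to two slices, we find that $(\mathrm{id}\otimes\varphi_i)(q^{-1})$ is algebraic. Multiply it by $h^{\dim M_i-2}$ for an ample class $h$ on $M_i$. By the Fujiki relation the product acts on the transcendental part of $\cH^2(M_i,\QQ)$ as a nonzero multiple of $\varphi_i$. Its action on the N\'eron--Severi group can be corrected by products of curves and divisors. Hence $\varphi_i$ is algebraic, and so is $\varphi_i^{-1}$ by symmetry. Finally, $\varphi_2^{-1}f\varphi_1$ is algebraic by \cite{Mar24}.
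\end{proof}

\begin{rem}
O'Grady notes in \cite{OG26b} that he knows no stable projectively hyperholomorphic bundle on a manifold of $K3^{[n]}$ type whose discriminant is not a multiple of $c_2$. For $n\geq4$ the $Q_F$ are such bundles. Indeed, $\kappa(\Psi\EE)$ is a multiple of $c_2$ by \cite{OG24}, hence so are $A_0$ and $A_1$. By (\ref{eqkappa}) and the proof of Lemma \ref{lemmarkman}, $\kappa(Q_F)$ is then a nonzero multiple of $q^{-1}$ modulo $c_2$. These two classes are independent for $n\geq4$ \cite{Mar20}.
\end{rem}

\begin{rem}\label{remnonew}
Let $M'$ be any component of positive dimension as in Lemma \ref{lemtwistor}, with $\omega$ generic. The class of the $L^2$-metric is a nonzero multiple of the fibre integral of $\kappa\cdot\omega^{\dim X'-1}$, where $\kappa$ refers to the universal bundle. So the component of $\kappa$ in $\cH^2(M')\otimes\cH^2(X')$ is nonzero. For very general $t$ the Hodge structure $\cH^2(X'_t,\QQ)$ is irreducible, and therefore $b_2(M')\geq b_2(X')$. By \cite{FWZ26}, an irreducible symplectic manifold of dimension $2m\geq20$ with $b_2\geq23$ is of $K3^{[m]}$ type. Thus, if $X'$ is of $K3^{[n]}$ type, every irreducible symplectic $M'$ of dimension at least $20$ belongs to the same series.
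\end{rem}

\newpage
\end{document}
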